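\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{notation}{Notation}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\W}{\mathsf W}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The half-infinite XXZ chain with a generic boundary]{Spectral decomposition of the half-infinite XXZ spin chain with a generic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

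\begin{abstract}
The half-infinite XXZ spin chain is diagonalized in the whole massive regime $\Delta<-1$, for every real boundary field that is not parallel to the anisotropy axis. The spinon states built on one, two or four boundary states are proved to be complete, and their energies are given in closed form. In each N\'eel sector, the $q$-Onsager algebra and the transfer matrices generate each other's commutant. All ground states of the chain are determined: there are two pure ones on one side of an explicit hyperbola in the plane of boundary fields, and a single one on the other side.
\end{abstract}

\maketitle

{\small MSC: 81R50; 81R10; 82B23; 82B10.}

{\small {\bf Keywords}: Open XXZ spin chain, $q$-Onsager algebra, $q$-vertex operators, Completeness, Boundary bound states.}

\section{Introduction}

The vertex operator approach \cite{DFJMN,JM} describes the antiferromagnetic XXZ chain directly in infinite volume. States are sought in the level one modules of $U_q(\widehat{sl_2})$. Local operators are expressed through $q$-vertex operators of type I, and the particles, called spinons, are created by those of type II. A boundary breaks the quantum affine symmetry, and Baseilhac and Belliard \cite{BB13,BB17} identified what survives: for a generic boundary field, the Hamiltonian formally commutes with the $q$-Onsager algebra. They anticipated that the common eigenspaces of the conserved quantities are irreducible modules over this algebra, and left the solution of the generic model as an open problem \cite[Section 4]{BB17}.

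The model is
\begin{equation}\label{Ham}
-\frac12\sum_{k\ge1}\Big(\sigma_1^{k+1}\sigma_1^k+\sigma_2^{k+1}\sigma_2^k+\Delta\sigma_3^{k+1}\sigma_3^k\Big)+h_\parallel\sigma_3^1-h_\perp\sigma_1^1 ,
\end{equation}
with $\Delta=(q+q^{-1})/2$, $q=-x$ and $x=e^{-\eta}\in(0,1)$. After a rotation about the third axis and a spin reversal, any real field that is not longitudinal has $h_\parallel\ge0$ and $h_\perp>0$.

For $h_\perp=0$, Jimbo, Kedem, Kojima, Konno and Miwa \cite{JKKKM} found two vacuum vectors by bosonization and predicted the fields for which they exist; see \cite{KS,GDT} for the Bethe ansatz picture. Triangular boundaries were treated in \cite{BB13,BKo}. For unconstrained non-diagonal fields, Qiao, Cao, Yang, Shi and Wang \cite{QCYSW} derived the surface energy and the spinon dispersion from patterns of zeros of transfer matrix eigenvalues observed numerically. Results by separation of variables are reviewed in \cite{NT}. These works do not prove that the proposed states exhaust the spectrum of the infinite system. For the chain without boundary, N\'eel order was proved for all $\Delta<-1$ in \cite{ADW}, and the ground states were classified for large $|\Delta|$ in \cite{Mat}.

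In this paper we solve the spectral problem for \eqref{Ham}. The quadrant $h_\parallel\ge0$, $h_\perp>0$ is parametrized bijectively by $-1\le r_1<0<r_2<1$ through
\[
h_\parallel=\frac{\sinh\eta}{2}\,\frac{(1+r_1)(1+r_2)}{(1-r_1)(1-r_2)},\qquad
h_\perp=\frac{2\sinh\eta\,\sqrt{-r_1r_2}}{(1-r_1)(1-r_2)}
\]
(the numbers $(1+r_j)/(1-r_j)$ are elliptic coordinates). Put $J=\{j:|r_j|>x\}$. With $h_\pm=(|\Delta|\pm1)/2$, one has
\begin{equation}\label{J}
1\in J\iff h_\parallel^2<h_-(h_-+h_\perp^2),\qquad 2\in J\iff h_\parallel^2>h_+(h_+-h_\perp^2).
\end{equation}
The spinon energy is the meromorphic function given for $x<|z|<x^{-1}$ by
\begin{equation}\label{eps}
\varepsilon(z)=\sinh\eta\sum_{k\in\mathbb Z}\frac{(-z)^k}{\cosh k\eta}.
\end{equation}
It is a multiple of the Jacobi function $\mathrm{dn}$ of nome $x$, and maps the unit circle onto $[\varepsilon(1),\varepsilon(-1)]\subset(0,\infty)$. For $j\in J$ put $E_j=\varepsilon(q/r_j)$. By the standard properties of $\mathrm{dn}$,
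\begin{equation}\label{Ej}
0\le E_1<\varepsilon(1),\qquad E_2>\varepsilon(-1).
\end{equation}
Let $\cD_n=\{z\in\C^n:|z_l|=1,\ 0<\arg z_1<\dots<\arg z_n<\pi\}$, a single point if $n=0$. The N\'eel sectors $\cH^{(0)},\cH^{(1)}$ are the Hilbert space completions of the two level one modules. The spins, the $q$-Onsager generators $\W_0,\W_1$ and the transfer matrices $T(\zeta)$ act on them as described in Section 2.

\begin{thm}\label{main}
Let $\Delta<-1$, $h_\parallel\ge0$ and $h_\perp>0$.
\begin{enumerate}
\item The local observables act irreducibly and inequivalently on $\cH^{(0)}$ and $\cH^{(1)}$. The time evolution defined by \eqref{Ham} is implemented by a self-adjoint operator $H$. There are explicit unitary isomorphisms
\begin{equation}\label{decomp}
\cH^{(i)}\cong\bigoplus_{\beta\subset J}\ \bigoplus_{\substack{n\ge0\\ n+|\beta|\equiv i\ (2)}}L^2\big(\cD_n;(\C^2)^{\ot n}\big)
\end{equation}
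under which $H$ is the multiplication by $\sum_{j\in\beta}E_j+\sum_{l=1}^n\varepsilon(z_l)$.
\item The $q$-Onsager algebra acts on \eqref{decomp} fibre by fibre. Outside a null set, the fibres are irreducible and pairwise non-isomorphic. On $\cH^{(i)}$, the von Neumann algebra generated by $\W_0,\W_1$ and the one generated by the $T(\zeta)$ are each other's commutant.
\item Let $\omega_\beta$ be the state defined by the summand $(\beta,n=0)$. If $1\in J$, the ground states of \eqref{Ham} are exactly the convex combinations of $\omega_\emptyset$ and $\omega_{\{1\}}$. If $1\notin J$, then $\omega_\emptyset$ is the only ground state.
\end{enumerate}
\end{thm}

Part (3) concerns all states on the $C^*$-algebra of observables. So the identification of the physical states with vectors in level one modules, which is a hypothesis in \cite{JKKKM,BB13,BKo}, is here part of the conclusion. We use the vertex operator literature only for algebraic facts, which are stated where they are needed.

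The paper is arranged as follows. Section 2 sets up the Hilbert space and shows that the type II operators have bounded modes. Section 3 constructs the boundary states and finds the analytic structure of the spinon wave functions. Completeness is proved in Section 4, where the $q$-Onsager symmetry supplies the orthogonality relations. Section 5 treats the Hamiltonian and its ground states. Section 6 contains some remarks, and the norms of the boundary states are computed in Appendix A.

\begin{notation}
We write $(z;p)_\infty=\prod_{k\ge0}(1-zp^k)$ and $(z)_\infty=(z;q^4)_\infty$. Throughout, $z=\xi^2$ and $z_l=\xi_l^2$. The unit circle $\T$ carries its normalized Haar measure. Inner products are antilinear in the first argument.
\end{notation}

\section{The Hilbert space and the $q$-vertex operators}

\subsection{Level one modules}
As in \cite{JM,BB17}, the coproduct of $U_q(\widehat{sl_2})$ sends $e_j$ to $e_j\ot1+q^{h_j}\ot e_j$ and $f_j$ to $f_j\ot q^{-h_j}+1\ot f_j$. On the evaluation module $V_\xi=\C v_+\oplus\C v_-$,
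\[
e_1=\xi\sigma_+,\quad e_0=\xi\sigma_-,\quad f_1=\xi^{-1}\sigma_-,\quad f_0=\xi^{-1}\sigma_+,\quad q^{h_1}=q^{-h_0}=q^{\sigma_3}.
\]
The intertwiner $\check R(\zeta):V_{\zeta\xi}\ot V_\xi\to V_\xi\ot V_{\zeta\xi}$ fixes $v_\pm\ot v_\pm$, and
\[
\check R(\zeta)\,v_\pm\ot v_\mp=\frac{(1-q^2)\zeta\,v_\pm\ot v_\mp+q(1-\zeta^2)\,v_\mp\ot v_\pm}{1-q^2\zeta^2}.
\]
It is unitary for $\zeta\in\T$.

Let $\cV=V(\Lambda_0)\oplus V(\Lambda_1)$, with highest weight vectors $|0\ra,|1\ra$. Let $D$ be the principal degree, with $D|i\ra=0$. There is a unique Hermitian form on $\cV$ for which $|0\ra,|1\ra$ are orthonormal, $h_j^\dagger=h_j$ and $e_j^\dagger=f_jq^{h_j-1}$. It is positive definite. Indeed, multiplying $f_j$ by the central sign $(-1)^{h_j-1}$ replaces $q$ by $x$. For $0<x\le1$ the form is nondegenerate and continuous in $x$ on weight spaces of constant dimension, and it is positive at $x=1$ \cite[Theorem 11.7]{Kac}. The completion of $\cV$ is $\cH=\cH^{(0)}\oplus\cH^{(1)}$.

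We need the functions
\begin{gather*}
g=\frac{(q^2)_\infty}{(q^4)_\infty},\qquad c(z)=\frac{(z)_\infty}{(q^{-2}z)_\infty},\qquad \chi(z)=\frac{(qz)_\infty}{(q^3z)_\infty},\\
\tau(\zeta)=\zeta^{-1}\frac{\chi(\zeta^2)}{\chi(\zeta^{-2})},\qquad
\kappa(\zeta)=\zeta\,\frac{(q^4\zeta^2)_\infty(q^2\zeta^{-2})_\infty}{(q^4\zeta^{-2})_\infty(q^2\zeta^2)_\infty}.
\end{gather*}
Note that $\tau(\zeta^{-1})=\tau(x\zeta)=\tau(\zeta)^{-1}$.

The $q$-vertex operators are the intertwiners
\[
\Phi(\zeta)=\sum_\mu\Phi_\mu(\zeta)\ot v_\mu:\cV\to\cV\ot V_\zeta,\qquad
\Psi(\xi)=\sum_\mu v_\mu\ot\Psi_\mu(\xi):\cV\to V_\xi\ot\cV
\]
that exchange the two summands of $\cV$. They are formal series, and the coefficient of $\zeta^{-k}$, or of $\xi^{-k}$, lowers $D$ by $k$. They are determined by
\[
\la1|\Psi_-|0\ra=\la0|\Psi_+|1\ra=1,\qquad\la1|\Phi_-|0\ra=\la0|\Phi_+|1\ra=g^{1/2}.
\]
Thus $\Phi$ is $g^{1/2}$ times the operator of \cite{JM}, and $\Psi_\mu(\xi)=\Psi^*_{-\mu}(\xi/x)$ in the notation used there. Write $\Psi_\mu(\xi)=\sum_k\Psi_{\mu,k}\xi^{-k}$. The adjoint of an intertwiner is an intertwiner, so uniqueness gives
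\begin{equation}\label{adj}
\Phi_\mu(\zeta)^\dagger=\Phi_{-\mu}\big(1/(x\bar\zeta)\big),\qquad \Psi_{\mu,k}^\dagger=x^k\Psi_{-\mu,-k}.
\end{equation}
A product $\Psi(\xi_1)\cdots\Psi(\xi_n)$ takes values in $V_{\xi_n}\ot\dots\ot V_{\xi_1}\ot\cV$. The following facts are taken from \cite{DFJMN} and \cite[Chapter 6 and Appendix]{JM}.

\smallskip
\noindent(V1) The inversion relations hold as convergent series of matrix elements. By \eqref{adj} they say that $\Phi(\zeta):\cH\to\cH\ot\C^2$ is unitary for $\zeta\in\T$. For $\zeta_1,\zeta_2\in\T$,
\[
(\Phi(\zeta_2)\ot1)\Phi(\zeta_1)=\kappa(\zeta_1/\zeta_2)^{-1}\check R(\zeta_1/\zeta_2)\,(\Phi(\zeta_1)\ot1)\Phi(\zeta_2).
\]

\noindent(V2) The matrix elements of $N(\xi_1,\xi_2)=c(z_2/z_1)^{-1}\Psi(\xi_1)\Psi(\xi_2)$ are Laurent polynomials. With $\Omega=v_+\ot v_-+v_-\ot v_+$, one has $N(\xi,x\xi)=\Omega\ot\mathrm{id}$ and
\begin{equation}\label{exch}
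N(\xi_2,\xi_1)=\tilde R(\xi_2/\xi_1)N(\xi_1,\xi_2),\qquad\tilde R(\zeta)=\frac{1-q^2\zeta^2}{\zeta(\zeta^2-q^2)}\check R(\zeta).
\end{equation}
By the intertwining property, all of this follows from the two-point function $\la0|N(\xi_1,\xi_2)|0\ra=v_-\ot v_++\frac{\xi_2}{x\xi_1}v_+\ot v_-$ and the Dynkin diagram symmetry.

\smallskip
\noindent(V3) The following identity holds, and both sides have Laurent polynomial matrix elements:
\[
\frac{x\zeta}{\xi}\,\chi\Big(\frac{z}{q^2\zeta^2}\Big)\Phi_\nu(\zeta)\Psi_\mu(\xi)=\chi\Big(\frac{q^2\zeta^2}{z}\Big)\Psi_\mu(\xi)\Phi_\nu(\zeta).
\]

\subsection{Boundedness of the type II modes}
We rewrite \eqref{exch} as a generalized commutation relation in the spirit of \cite{LW}. All its terms turn out to be positive.

\begin{lem}\label{bounded}
One has $\|\Psi_{\mu,k}\|^2\le1+x^{2k}$. The operators $\Psi_{\mu,k}$ act irreducibly on $\cH$.
\end{lem}

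\begin{proof}
Let $v$ be a homogeneous unit vector, $n_k=\sum_\mu\|\Psi_{\mu,k}v\|^2$ and $\zeta=\xi_2/\xi_1$. By \eqref{adj} and (V2),
\[
\sum_kx^{-k}n_k\zeta^{-k}=\sum_\mu\la v,\Psi_{-\mu}(\xi_1)\Psi_\mu(\xi_2)v\ra=c(\zeta^2)p(\zeta),
\]
where $p$ is a Laurent polynomial with $p(x)=2$. The matrix $\check R(\zeta)$ is symmetric and has eigenvalue $(\zeta-x)/(1-x\zeta)$ on $\Omega$. So \eqref{exch} gives $\zeta(\zeta+x)p(1/\zeta)=(1+x\zeta)p(\zeta)$. Hence $p=(1+\zeta/x)p_0$, where $p_0$ is a Laurent polynomial with $p_0(1/\zeta)=p_0(\zeta)$ and $p_0(x)=1$.

By the $q$-binomial theorem, the series $(1+x\zeta)(q^6\zeta^2)_\infty/(q^4\zeta^2)_\infty$ has nonnegative coefficients and constant term $1$. Multiplying by it, we get a series $\sum_k\alpha_k\zeta^k$ with $\alpha_{-k}\ge x^{-k}n_k\ge0$, and
\[
\sum_k\alpha_k\zeta^k=\frac{(1-\zeta^2)p_0(\zeta)}{(1-x\zeta)(1-\zeta/x)}=1+\sum_{k\ge1}(x^k+x^{-k})\zeta^k+\frac{(1-\zeta^2)(p_0(\zeta)-1)}{(1-x\zeta)(1-\zeta/x)}.
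\]
The last term is a Laurent polynomial that changes sign under $\zeta\to1/\zeta$. Therefore $\alpha_k+\alpha_{-k}=x^k+x^{-k}$, and $n_k\le1+x^{2k}$.

Let $\cV_0$ be the joint kernel of the $\Psi_{\mu,k}$ with $k>0$. It is graded and compatible with the two summands. It is stable under $e_0,e_1$, because their action on $V_\xi$ involves no negative power of $\xi$. If it contained a nonzero vector of positive degree, it would thus contain $f_0|0\ra$ or $f_1|1\ra$. But $\Psi(\xi)f_0|0\ra=\xi^{-1}v_+\ot|1\ra+\cdots$, and likewise for $f_1|1\ra$. So $\cV_0=\C|0\ra\oplus\C|1\ra$.

This space is cyclic: otherwise a vector of lowest degree orthogonal to its orbit would lie in $\cV_0$. The operators $\Psi_{\pm,0}$ act irreducibly on $\cV_0$. So an operator commuting with all modes is a scalar on $\cV_0$, hence on $\cH$.
\end{proof}

Let $\alpha(\xi)=\sum_k\alpha_k\xi^k$ be holomorphic near the annulus $\mathbb A=\{x\le|\xi|\le1\}$. Then $\Psi_\mu[\alpha]=\sum_k\alpha_k\Psi_{\mu,k}$ converges in norm. For $\zeta\in\T$, both scalar factors in (V3) are holomorphic near $\mathbb A$, the right one has no zero there, and their ratio is $\tau_\zeta(\xi):=\tau(\zeta/\xi)$. Pair (V3) with Laurent polynomials in $\xi$ and pass to the limit. This gives
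\begin{equation}\label{shift}
\Phi(\zeta)^\dagger(\Psi_\mu[\alpha]\ot1)\Phi(\zeta)=\Psi_\mu[\tau_\zeta\alpha].
\end{equation}
The function $\tau_\zeta$ has modulus $1$ on $\partial\mathbb A$, hence modulus less than $1$ inside. Its only zeros in $\mathbb A$ are the simple zeros $\xi^2=q\zeta^2$.

\subsection{The $q$-Onsager algebra}
The algebra $O_q$ has generators $\W_0,\W_1$. Its relations are
\[
[\W_0,[\W_0,[\W_0,\W_1]_q]_{q^{-1}}]=(q+q^{-1})^2[\W_0,\W_1]
\]
and the same with $0\leftrightarrow1$, where $[X,Y]_q=qXY-q^{-1}YX$. If $U$ is a $U_q(\widehat{sl_2})$-module and $M$ is an $O_q$-module, then $O_q$ acts on $U\ot M$ by \cite[Section 2.1]{BB17}
\[
\W_0\mapsto(e_1+e_1^\dagger)\ot1+q^{h_1}\ot\W_0,\qquad\W_1\mapsto(e_0+e_0^\dagger)\ot1+q^{h_0}\ot\W_1 .
\]
Any two scalars $(\epsilon_+,\epsilon_-)$ define a one-dimensional module $\C_\epsilon$. One checks directly that the reflection matrix \cite{GZ}
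\begin{equation}\label{K}
K(\zeta;\epsilon)=\begin{pmatrix}\zeta\epsilon_++\zeta^{-1}\epsilon_-&\frac{\zeta^2-\zeta^{-2}}{q-q^{-1}}\\[1mm] \frac{\zeta^2-\zeta^{-2}}{q-q^{-1}}&\zeta\epsilon_-+\zeta^{-1}\epsilon_+\end{pmatrix}
\end{equation}
is a module map $V_\zeta\ot\C_\epsilon\to V_{1/\zeta}\ot\C_\epsilon$. For real $\epsilon_\pm$ and $\zeta\in\T$, it is a multiple of a unitary matrix.

Put $\theta(y)=(y-y^{-1})/(q-q^{-1})$, so that $\theta(-1/y)=\theta(y)$. Define $a,b>0$ by $r_1=-a/b$ and $r_2=1/(ab)$. The boundary term of \eqref{Ham} is that of \cite{BB17} with $k_\pm=1$ and $(\epsilon_+,\epsilon_-)=(\theta(a),\theta(b))$. Accordingly, $O_q$ acts on $\cV$ by
\[
\W_0=e_1+e_1^\dagger+\theta(a)q^{h_1},\qquad\W_1=e_0+e_0^\dagger+\theta(b)q^{h_0}.
\]
A $2\times2$ computation shows that, in $V_\xi\ot M$,
\begin{equation}\label{eig}
\begin{aligned}
\W_0w=\theta(y)w&\ \Longrightarrow\ (y\xi v_++v_-)\ot w\ \text{ has $\W_0$-eigenvalue }\theta(qy),\\
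\W_1w=\theta(y)w&\ \Longrightarrow\ (v_++y\xi v_-)\ot w\ \text{ has $\W_1$-eigenvalue }\theta(qy).
\end{aligned}
\end{equation}
Replacing $y$ by $-1/y$ gives the other eigenvalue, $\theta(y/q)$. The numbers $\theta(q^ma)$ are distinct when $m$ has a fixed parity.

Let $U_1$ be the subalgebra generated by $e_1,f_1,q^{\pm h_1}$. Iterating \eqref{eig}, we see that on a finite-dimensional $U_1$-module $\W_0$ has one eigenvalue $\theta(q^ma)$ for each weight $m$. The space $\cV$ is an orthogonal sum of such modules. So $\W_0$ is essentially self-adjoint, and its spectral projections preserve $\cV$. The same holds for $\W_1$.

\subsection{Spins and transfer matrices}
Iterating $\Phi(1)$ gives unitaries $\cH\cong\cH\ot(\C^2)^{\ot L}$, with site $1$ on the right. They define a representation $\pi$ on $\cH$ of the quasi-local algebra $\fA$, the closure of the union of the algebras $\fA_L=\mathrm{End}\,(\C^2)^{\ot L}$. This representation preserves both sectors. Put $\Sigma(Y)=\Phi(1)^\dagger(Y\ot1)\Phi(1)$. The commutant of $\pi(\fA_L)$ is the range of $\Sigma^L$.

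Let $\hat K(\zeta)$ be the matrix $K(\zeta;\theta(a),\theta(b))$ divided by its norm. Following \cite{JKKKM}, put
\begin{equation}\label{T}
T(\zeta)=\Phi(\zeta^{-1})^\dagger\big(1\ot\hat K(\zeta)\big)\Phi(\zeta),\qquad\zeta\in\T,\quad\zeta^2\ne-1.
\end{equation}
This operator is unitary, strongly continuous in $\zeta$, and preserves the sectors. The blocks of $\Phi(\zeta)$ between finite-dimensional $U_1$-submodules are $U_1$-maps, and $\hat K$ is an $O_q$-map. Hence $T(\zeta)$ commutes with the spectral projections of $\W_0$, and similarly with those of $\W_1$.

\section{Boundary states and spinon wave functions}

In this section and in Appendix A, $a,b>0$ are arbitrary. The Dynkin diagram symmetry exchanges $0\leftrightarrow1$, $v_+\leftrightarrow v_-$ and $a\leftrightarrow b$. So it suffices to give the proofs for the boundary states of the sector $0$.

\subsection{Four boundary states}
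To each $\beta\subset\{1,2\}$ we attach the sector $i\equiv|\beta|$ mod $2$, a one-dimensional module $\C_\beta$, and two parameters:
\[
\begin{array}{c|cccc}
\beta&\emptyset&\{1\}&\{2\}&\{1,2\}\\ \hline
\W_0&\theta(a)&\theta(qa)&\theta(a/q)&\theta(a)\\
\W_1&\theta(qb)&\theta(b)&\theta(b)&\theta(b/q)\\
(s_1,s_2)&(r_1,r_2)&(r_1^{-1},r_2)&(r_1,r_2^{-1})&(r_1^{-1},r_2^{-1})
\end{array}
\]
We write $K_\beta$ for the matrix \eqref{K} of $\C_\beta$. We write $\beta^j$ for the symmetric difference of $\beta$ and $\{j\}$. The next lemma is an instance of the quantum Iwasawa decomposition; compare \cite{Kolb}.

\begin{lem}\label{spherical}
One has $V(\Lambda_i)=O_q|i\ra$. There is a unique module map $\la B_\beta,\cdot\,\ra:V(\Lambda_i)\to\C_\beta$ with value $1$ on $|i\ra$. It depends continuously on $a,b$.
\end{lem}

\begin{proof}
The vector $|0\ra$ is killed by $\W_0-\theta(a)$ and by $(\W_1-\theta(qb))(\W_1-\theta(b/q))$. Let $Q$ be the quotient of $O_q$ by the left ideal generated by these two elements, filtered by word length. The top degree parts of $\W_0,\W_1$ on $\cV$ are $e_1^\dagger,e_0^\dagger$. So $Q\to V(\Lambda_0)$ is onto in each filtration degree.

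The leading terms of the relations of $O_q$ are the $q$-Serre relations. Hence $\mathrm{gr}\,Q$ is a quotient of $U_q^-/(U_q^-f_1+U_q^-f_0^2)=V(\Lambda_0)$. Comparing dimensions gives $Q\cong V(\Lambda_0)$, which proves existence and uniqueness. A basis of words in the $e_j^\dagger$ and the corresponding words in $\W_0,\W_1$ are related by a unitriangular matrix polynomial in $\theta(a),\theta(b)$. This gives the continuity.
\end{proof}

We extend the functional by zero to the other summand of $\cV$. At this stage $B_\beta$ is only a formal sum of homogeneous vectors. The following is proved in Appendix A, using Proposition \ref{wave} below.

\begin{prop}\label{norm}
If $|s_1|,|s_2|<x^{-1}$, then $B_\beta\in\cH$, and
\[
\|B_\beta\|^2=\frac{(s_1s_2)_\infty}{(q^2s_1s_2)_\infty\,(q^6;q^8)_\infty}\prod_{j=1,2}\frac{(q^4s_j^2;q^8)_\infty}{(q^2s_j^2;q^8)_\infty}.
\]
\end{prop}

For the parameters of the Introduction, the hypothesis says that $\beta\subset J$. At $s_2=0$ the formula reduces to \cite[(4.6)]{JKKKM}.

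\subsection{Wave functions}
For $v\in\cV$ put
\begin{equation}\label{F}
F_n^\beta(v;\xi_1,\dots,\xi_n)=\la B_\beta,\Psi(\xi_1)\cdots\Psi(\xi_n)v\ra .
\end{equation}
This is an iterated Laurent series with values in $M_\beta(\xi)=V_{\xi_n}\ot\dots\ot V_{\xi_1}\ot\C_\beta$, and it is $O_q$-linear in $v$.

\begin{prop}\label{wave}
For each $v\in\cV$ there is a vector-valued Laurent polynomial $P$ such that
\begin{equation}\label{FP}
F_n^\beta(v;\xi)=\prod_l\varphi(z_l)\prod_{l<m}c(z_m/z_l)\,c(z_lz_m)\;P(\xi),
\end{equation}
where
\begin{equation}\label{phi}
\varphi(z)=\frac{(z^2;q^8)_\infty}{(q^2z^2;q^8)_\infty}\prod_{j=1,2}\frac{(qs_jz)_\infty}{(q^{-1}s_jz)_\infty}.
\end{equation}
If $\xi_*^2=q/s_j$, there is a nonzero vector $u(\xi_*)\in\C^2$ such that
\begin{equation}\label{bres}
\frac{F^\beta_{n+1}(v;\xi_1,\dots,\xi_{n+1})}{\varphi(z_1)}\bigg|_{\xi_1=\xi_*}=F_n^{\beta^j}(v;\xi_2,\dots,\xi_{n+1})\ot u(\xi_*).
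\end{equation}
\end{prop}

\begin{proof}
Put $b'=b$ if $\beta=\emptyset$ and $b'=-1/b$ if $\beta=\{1,2\}$. Then $\W_1=\theta(qb')$ on $\C_\beta$, and $s_1,s_2$ are the two numbers $-a'/b'$ with $a'\in\{a,-1/a\}$.

\emph{Step 1: one spinon.} The vector $F_1^\beta(|1\ra;\xi)$ has $\W_1$-eigenvalue $\theta(b)$. By \eqref{eig} it equals $\varphi(z)u(\xi)$, where
\[
u(\xi)=v_+-\frac{\xi}{qb'}\,v_-
\]
and $\varphi\in1+z\C[[z]]$ is still to be determined. From \eqref{K},
\[
K_\beta(\xi)u(\xi)=\ell(\xi)u(1/\xi),\qquad\ell(\xi)=\frac{qb'}{(q-q^{-1})\xi}\,(1-s_1z/q)(1-s_2z/q).
\]
The vector $|1\ra$ generates $V(\Lambda_1)$, and $O_q$ acts on $V_\xi\ot\C_\beta$ by Laurent polynomials. So for every $v$, the function $P=F_1^\beta/\varphi$ is a Laurent polynomial and
\begin{equation}\label{refl}
\ell(\xi)P(1/\xi)=K_\beta(\xi)P(\xi).
\end{equation}
If $\xi_*^2=q/s_j=-qb'/a'$, then $u(\xi_*)$ is proportional to $a'\xi_*v_++v_-$. It therefore spans a submodule on which $(\W_0,\W_1)=(\theta(qa'),\theta(b))$. By the table, this submodule is $\C_{\beta^j}$. Lemma \ref{spherical} gives $P(\xi_*)=\la B_{\beta^j},v\ra u(\xi_*)$. Applied to the coefficients of $\Psi(\xi_2)\cdots\Psi(\xi_{n+1})v$, this is \eqref{bres}.

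\emph{Step 2: polynomiality.} Let $\ord_l$ and $\deg_l$ be the infimum and supremum of the exponents of $\xi_l$ in a series. The matrix $\zeta\tilde R(\zeta)$ has finite invertible limits at $0$ and $\infty$. The matrix $\xi K_\beta(\xi)/\ell(\xi)$ has one at $0$. Thus, for Laurent polynomials, relation \eqref{exch} in $(\xi_l,\xi_{l+1})$ and relation \eqref{refl} in $\xi_1$ imply respectively
\begin{equation}\label{degs}
\ord_l=\ord_{l+1}-1,\quad\deg_{l+1}=\deg_l+1\qquad\text{and}\qquad\deg_1=1-\ord_1 .
\end{equation}
Consider $\prod_{l<m}c(z_m/z_l)^{-1}\Psi(\xi_1)\cdots\Psi(\xi_n)v$. Fix its total degree and the exponents of all variables except $\xi_l,\xi_{l+1}$. By (V2), what remains is a Laurent polynomial satisfying \eqref{exch}. Since $\ord_n>-\infty$, all the $\ord_l$ are bounded below.

Define the series $P$ by \eqref{FP}. It is obtained from the previous series by applying $\la B_\beta,\cdot\,\ra$ and dividing by a symmetric power series with constant term $1$. So its exponents are bounded below, and its homogeneous components satisfy \eqref{exch}. The factor $\prod_{m>1}c(z_m/z_1)c(z_1z_m)$ is a power series in $z_2,\dots,z_n$ whose coefficients are Laurent polynomials invariant under $z_1\to1/z_1$. By Step 1, each coefficient of $P$ in $\xi_2,\dots,\xi_n$ is then a Laurent polynomial in $\xi_1$ satisfying \eqref{refl}. Now \eqref{degs} bounds $\deg_1$, and then every $\deg_l$. So $P$ is a Laurent polynomial.

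\emph{Step 3: the function $\varphi$.} Take $n=2$ and $v=|0\ra$. Then $\ord_2\ge0$, so $\deg_1\le2$ and $\deg_2\le3$. By (V2),
\[
P(\xi,x\xi)=p(z)\Omega,\qquad p(z)=\frac1{\varphi(z)\varphi(q^2z)c(q^2z^2)} .
\]
Thus $p$ is a polynomial of degree at most $2$ with $p(0)=1$. At $z=q/s_j$, relation \eqref{refl} gives $p(z)(1\ot K_\beta(\xi))\Omega=0$. If $s_j\ne\pm q$, then $K_\beta(\xi)\neq0$ there, so $p(q/s_j)=0$. As $s_1<0<s_2$, we get $p(z)=(1-s_1z/q)(1-s_2z/q)$. By continuity this holds for all $a,b$. The resulting equation for $\varphi$ has a unique solution in $1+z\C[[z]]$, namely \eqref{phi}.
\end{proof}

\section{Completeness and the $q$-Onsager symmetry}

From now on $\beta\subset J$. Then $F_n^\beta(v;\xi)$ is holomorphic near $\T^n$. Indeed, a denominator of \eqref{phi} can vanish on $\T$ only if $|s_j|=x$, and the factor $1-z^2$ then cancels it. The poles of $\varphi$ in the unit disc are the points $q/s_j$ with $j\in J$. They are simple, with nonzero residue, and lie in $x^2<|z|<1$.

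\subsection{The fibres}
The next lemma is contained in the classification of Ito and Terwilliger \cite{IT}. We include a short proof.

\begin{lem}\label{fibres}
For almost all $\xi\in\T^n$, the module $M_\beta(\xi)$ is irreducible. When it is irreducible, it determines $z_1,\dots,z_n$ up to permutations and inversions.
\end{lem}

\begin{proof}
We claim that if a finite-dimensional module $M$ has only scalar endomorphisms, then so has $V_\zeta\ot M$ for all but finitely many $\zeta$. Otherwise there is a traceless endomorphism $X_0+\zeta^{-1}X_1+\cdots$, rational in $\zeta$, with $X_0\ne0$. The terms of order $\zeta$ in its commutators with $\W_0,\W_1$ show that $X_0$ commutes with $\sigma_\pm\ot1$. So $X_0=1\ot Y$. The partial traces over $V_\zeta$ of the terms of order $1$ give $(q+q^{-1})[Y,\W_j]=0$. Hence $X_0$ is a traceless scalar, a contradiction. Since $\W_0,\W_1$ are Hermitian for $\xi\in\T^n$, the first assertion follows by induction.

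Let $M=M_\beta(\xi)$ be irreducible. Move $V_\zeta$ to the right with the matrices $\check R(\zeta/\xi_l)$, apply $K_\beta(\zeta)$, and move it back with the $\check R(\zeta\xi_l)$. This gives Sklyanin's operator $V_\zeta\ot M\to V_{1/\zeta}\ot M$ \cite{Skl}. By the claim, for generic $\zeta$ it is the only such module map up to a scalar.

Consider the extreme $\W_0$-eigenvector obtained by iterating \eqref{eig}. Each $\check R$ maps it to the corresponding vector with two parameters exchanged, because $\check R$ preserves the coefficient of $v_-\ot v_-$. The matrix $K_\beta$ contributes a factor independent of $\xi$. So the normalization of Sklyanin's operator, and hence its determinant, depend only on the isomorphism class of $M$. Since $\det\check R(\zeta)=(\zeta^2-q^2)/(1-q^2\zeta^2)$, this determinant determines the multiset $\{q^2z_l^{\pm1}\}$.
\end{proof}

Let $\Gamma_n$ be the group of order $4^nn!$ generated by the permutations, inversions and sign changes of the $\xi_l$. Up to a null set, $\T^n/\Gamma_n=\cD_n$. For $\gamma\in\Gamma_n$, the function $G=F_n^\beta(v;\cdot)$ satisfies
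\begin{equation}\label{sym}
G(\gamma\xi)=U_\gamma(\xi)G(\xi),
\end{equation}
where $U_\gamma(\xi):M_\beta(\xi)\to M_\beta(\gamma\xi)$ is a unitary module map, continuous on $\T^n$ and independent of $v$. For the exchange of $\xi_l$ and $\xi_{l+1}$, the inversion of $\xi_1$ and the sign change of $\xi_l$, these maps are respectively
\begin{equation}\label{S}
S(\xi_{l+1}/\xi_l),\qquad\frac{\varphi(1/z_1)}{\varphi(z_1)}\frac{K_\beta(\xi_1)}{\ell(\xi_1)},\qquad(-1)^{l+|\beta|+1}\sigma_3^l,
\end{equation}
where $S=-\check R/\kappa$. This follows from \eqref{exch}, \eqref{refl} and the parity of the modes. The $U_\gamma$ form a cocycle: by Lemma \ref{fibres} a closed product of them is a scalar, and it fixes $F_n^\beta$, which is not identically zero by \eqref{BX}.

Let $\cL_{n,\beta}$ be the space of solutions $G\in L^2(\T^n;(\C^2)^{\ot n})$ of \eqref{sym}, with the norm
\[
\|G\|^2=\frac1{(2g)^n\,n!\,\|B_\beta\|^2}\int_{\T^n}|G|^2 .
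\]
Restriction to a fundamental domain identifies it with $L^2(\cD_n;(\C^2)^{\ot n})$. Let $\Pi_n$ be the orthogonal projection onto it, that is, the average over $\Gamma_n$.

\subsection{The action of the modes}
Write $G_\mu$ for the component of $G$ along $v_\mu$ in the leftmost factor. Define $Z_{\mu,k}:\cL_{n+1,\beta}\to\cL_{n,\beta}$ by the first formula below; the second gives its adjoint:
\begin{equation}\label{Z}
Z_{\mu,k}G=\int_{\xi_{n+1}\in\T}\xi_{n+1}^k\,G_\mu,\qquad Z_{\mu,k}^\dagger G'=2g(n+1)\,\Pi_{n+1}\big(\xi_{n+1}^{-k}v_\mu\ot G'\big).
\end{equation}
Write $Fv$ for the family of all the $F_n^\beta(v;\cdot)$.

\begin{lem}\label{modes}
For $v\in\cV$,
\begin{equation}\label{action}
F\Psi_{\mu,k}v=\big(Z_{\mu,k}+x^kZ^\dagger_{-\mu,-k}+C_{\mu,k}\big)Fv .
\end{equation}
The only nonzero blocks of $C_{\mu,k}$ map $\cL_{n,\beta^j}$ to $\cL_{n,\beta}$, with $j\in J$. They have the form $\xi_*^kC_\mu^++(-\xi_*)^kC_\mu^-$, where $\xi_*^2=q/s_j$ and the $C^\pm_\mu$ are bounded and independent of $k$. For $n=0$ the $C_\mu^\pm$ are not all zero.
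\end{lem}

\begin{proof}
The function $F_n^\beta(\Psi_{\mu,k}v;\xi_1,\dots,\xi_n)$ is the residue at $\xi=0$ of
\[
\xi^{k-1}F_{n+1}^\beta(v;\xi_1,\dots,\xi_n,\xi)_\mu .
\]
Move the contour to $\T$. The integral over $\T$ is the term $Z_{\mu,k}$. For generic $\xi_1,\dots,\xi_n\in\T$, Proposition \ref{wave} shows that the poles crossed are simple. They are the $4n$ points $\pm x\xi_l^{\pm1}$ and the points $\pm\xi_*$.

Near $z=q^2$ one has $c(z)\sim g/(1-z/q^2)$. So, by (V2), minus the residue at $x\xi_n$ is
\[
\tfrac12\,g\,(x\xi_n)^k\,v_{-\mu}\ot F_{n-1}^\beta(v;\xi_1,\dots,\xi_{n-1}).
\]
By \eqref{sym} in the first $n$ variables, the $4n$ poles together contribute $4n\Pi_n$ applied to this function. This is the term $x^kZ_{-\mu,-k}^\dagger$.

At $\pm\xi_*$, move $\xi$ to the first place with the matrices $S(\xi_l/\xi)$. They are regular there, because $S(\zeta)$ is holomorphic for $x^2<|\zeta^2|<x^{-4}$. By \eqref{bres}, the residue is $(\pm\xi_*)^k$ times a bounded matrix function applied to $F_n^{\beta^j}(v;\cdot)$. Applying $\Pi_n$ to the whole identity gives the stated form.
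\end{proof}

\subsection{The Plancherel formula}
Let $G$ be a finite sum of elements of the $\cL_{n,\beta}$. Call $G$ \emph{admissible} if the functional $v\mapsto\la G,Fv\ra$ on $\cV$ is bounded. In that case define $IG\in\cH$ by $\la IG,v\ra=\la G,Fv\ra$. Thus $IG$ is the wave packet of the states $\Psi^*(\xi_n)\cdots\Psi^*(\xi_1)B_\beta$ with amplitude $G$.

\begin{lem}\label{split}
The components $G_{n,\beta}$ of an admissible $G$ are admissible. Admissible vectors in different spaces $\cL_{n,\beta}$ have orthogonal images under $I$.
\end{lem}

\begin{proof}
The map $F_n^\beta$ vanishes on $V(\Lambda_i)$ unless $n+|\beta|\equiv i$, so we may fix $i$. Let $\cL$ be a finite sum of the corresponding $\cL_{n,\beta}$. Let $\cP$ be the $*$-algebra generated by the spectral projections of $\W_0,\W_1$ on $\cL\oplus\cH^{(i)}$. These projections preserve $\cV$ and commute with $F$. So the graph of $I$, which is closed, is invariant under $\cP$, hence under $\cP''$.

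Let $E$ be the projection onto one eigenspace of $\W_0$ or $\W_1$. Its central support $\bar E\in\cP''$ is the projection onto the closure of $\cP E(\cL\oplus\cH^{(i)})$. By Lemma \ref{fibres}, $\bar E$ equals $1$ on $\cL_{n,\beta}$ if the eigenvalue occurs in $M_\beta(\xi)$, and $0$ otherwise.

By \eqref{eig} and the table, the spectra of $\W_0,\W_1$ on $M_\beta(\xi)$ determine $(n,\beta)$ within a sector. For each $(n,\beta)$, take the product over all $E$ of $\bar E$ or $1-\bar E$, according to whether the eigenvalue occurs. These products are mutually orthogonal projections in $\cP''$. They preserve $\cL$, $\cH^{(i)}$ and the graph of $I$, and on $\cL$ they are the projections onto the $\cL_{n,\beta}$. Both claims follow.
\end{proof}

\begin{thm}\label{plancherel}
The map $F$ extends to a unitary operator $\cH\to\bigoplus_{\beta\subset J}\bigoplus_{n\ge0}\cL_{n,\beta}$. In particular, for $v\in\cV$,
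\[
\|v\|^2=\sum_{\beta\subset J}\sum_{n\ge0}\frac1{(2g)^n\,n!\,\|B_\beta\|^2}\int_{\T^n}\big|\la B_\beta,\Psi(\xi_1)\cdots\Psi(\xi_n)v\ra\big|^2 .
\]
\end{thm}

\begin{proof}
Let $G$ be admissible. By Lemmas \ref{bounded} and \ref{modes},
\begin{equation}\label{rec}
\Psi_{\mu,k}^\dagger IG=I\big(Z_{\mu,k}^\dagger+x^kZ_{-\mu,-k}+C_{\mu,k}^\dagger\big)G,
\end{equation}
and the argument of $I$ on the right is admissible. We show by induction on $n$ that $I$ is defined and isometric on all of $\cL_{n,\beta}$. For $n=0$ this is Proposition \ref{norm}.

Assume it for $n$, and let $G\in\cL_{n,\beta}$. Then $Z^\dagger_{\mu,k}G$ is admissible by Lemma \ref{split}. Let $G'\in\cL_{n+1,\beta}$ be admissible. Using \eqref{rec} twice, together with \eqref{adj} and Lemma \ref{split}, we get
\begin{align*}
\la IG',IZ_{\mu,k}^\dagger G\ra&=\la IG',\Psi_{\mu,k}^\dagger IG\ra=x^k\la\Psi_{-\mu,-k}^\dagger IG',IG\ra\\
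&=\la IZ_{\mu,k}G',IG\ra=\la G',Z_{\mu,k}^\dagger G\ra .
\end{align*}
So $I$ is isometric on the span of the vectors $Z_{\mu,k}^\dagger G$. This span is dense in $\cL_{n+1,\beta}$, because the $Z_{\mu,k}$ have no common kernel there. Since $I$ is closed, the induction step follows.

By Lemma \ref{split}, $I$ extends to an isometry on the Hilbert sum. By \eqref{rec}, its range is invariant under all the modes. By Lemma \ref{bounded}, the range is $\cH$. Hence $F=I^\dagger$ is unitary.
\end{proof}

We now identify $\cH$ with this direct sum. Let $\cM_i$ be the von Neumann algebra generated on $\cH^{(i)}$ by the spectral projections of $\W_0,\W_1$.

\begin{cor}\label{commutant}
The commutant of $\cM_i$ consists of the multiplications by bounded scalar functions of $(n,\beta,z)$, $z\in\cD_n$.
\end{cor}

\begin{proof}
As in Lemma \ref{split}, the projection onto $\cL_{n,\beta}$ lies in $\cM_i$. Let $E$ be the projection for an extreme eigenvalue of $\W_0$ on $M_\beta(\xi)$. It has rank one in each fibre, so $E\cL_{n,\beta}\cong L^2(\cD_n)$. For $p\in\cP$, the operator $EpE$ acts there as multiplication by $\tr(E(\xi)p(\xi))$.

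These numbers determine an irreducible fibre up to isomorphism. By Lemma \ref{fibres}, they separate the points of a set of full measure in $\cD_n$. So the operators $EpE$ generate the maximal abelian algebra $L^\infty(\cD_n)$. An element of $\cM_i'$ is therefore a scalar multiplication on $E\cL_{n,\beta}$, and then on the dense subspace $\cP E\cL_{n,\beta}$. The converse is clear.
\end{proof}

\section{Spectrum and ground states of the Hamiltonian}

Let $H_L\in\fA_L$ be the sum of the terms of \eqref{Ham} supported on the first $L$ sites. The time evolution of $\fA$ is generated by the closure of $A\mapsto\lim_L\mathrm i[H_L,A]$, defined on local observables \cite[Theorem 6.2.4]{BR}. We write $\cH_{\le N}=\bigoplus_{n\le N,\beta}\cL_{n,\beta}$.

\subsection{Eigenvalues}
By Corollary \ref{commutant}, $T(\zeta)$ acts on $\cL_{n,\beta}$ as multiplication by a function $\Lambda_{n,\beta}$. Multiply $T(\zeta)$ by a phase, continuous in $\zeta$, so that $\Lambda_{0,\emptyset}=1$. By \eqref{shift} and \eqref{T},
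\[
T(\zeta)\Psi_\mu[\tau_\zeta\alpha]=\Psi_\mu[\tau_{1/\zeta}\alpha]T(\zeta).
\]
The ratio $\tau_\zeta/\tau_{1/\zeta}$ equals $t(\zeta;z):=\tau(\zeta/\xi)\tau(\zeta\xi)$. Insert \eqref{action}. The block from $\cL_{n+1,\beta}$ to $\cL_{n,\beta}$ gives $\Lambda_{n+1,\beta}=\Lambda_{n,\beta}\,t(\zeta;z_{n+1})$. The block from $\cL_{0,\beta^j}$ to $\cL_{0,\beta}$ gives $\Lambda_{0,\beta^j}=\Lambda_{0,\beta}\,t(\zeta;q/s_j)$. Thus
\begin{equation}\label{Lambda}
\Lambda_{n,\beta}=\prod_{j\in\beta}t(\zeta;q/r_j)\prod_{l=1}^nt(\zeta;z_l).
\end{equation}

For $x<|z|\le1$, the function $t(\zeta;z)$ has no pole in $1<|\zeta^2|<x^{-2}$, and its zeros there are $\zeta^2=z^{\pm1}/q$. So \eqref{Lambda}, as a function of $\zeta$, determines $(n,\beta,z)$. The one exception is $r_1=-1$, where $t(\zeta;q/r_1)=1$; there the sector decides whether $1\in\beta$. Hence the $T(\zeta)$ generate $\cM_i'$. This proves part (2) of Theorem \ref{main}.

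Let $H$ be the multiplication operator described in Theorem \ref{main}. Since $\zeta\partial_\zeta\log\tau(\zeta)=-2\sum_k\zeta^{2k}/(q^k+q^{-k})$, we have $\partial_\zeta t(1;z)=-2\varepsilon(z)/\sinh\eta$. Therefore
\begin{equation}\label{deriv}
Hv=-\frac{\sinh\eta}2\lim_{\zeta\to1}\frac{T(\zeta)v-v}{\zeta-1}\qquad(v\in\cH_{\le N}).
\end{equation}
Conversely, by Fatou's lemma, any $v$ for which the limit exists lies in the domain of $H$ and satisfies \eqref{deriv}.

By (V1), on $\cH\ot(\C^2)^{\ot L}$ the operator $T(\zeta)$ equals, up to a phase that tends to $1$,
\[
(\Phi(\zeta^{-1})^\dagger\ot1)\,K^{(L)}(\zeta)\,(\Phi(\zeta)\ot1),\qquad K^{(L)}=\check R_L\cdots\check R_1\hat K_1\check R_1\cdots\check R_L .
\]
Here $\check R_l=\check R(\zeta)$ acts on the factors $l+1,l$, and $\hat K_1=\hat K(\zeta)$ on the factor $1$. From the explicit matrices, $K^{(L)}(1)=1$ and $\partial_\zeta K^{(L)}(1)=-2H_{L+1}/\sinh\eta+\mathrm{const}$.

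An element $A\in\fA_L$ commutes with $\Phi(\zeta^{\pm1})\ot1$. So $[T(\zeta),\pi(A)]/(\zeta-1)$ converges strongly to $-2\pi([H_{L+1},A])/\sinh\eta$. It follows that
\begin{equation}\label{comm}
[H,\pi(A)]=\pi([H_{L+1},A])
\end{equation}
on the core $\bigcup_N\cH_{\le N}$, hence on the domain of $H$. Thus $e^{\mathrm itH}$ implements the time evolution.

\subsection{Irreducibility of the N\'eel sectors}

\begin{lem}\label{mixing}
Let $Y$ be a polynomial in the modes $\Psi_{\mu,k}$. As $L\to\infty$ through even values, $\Sigma^L(Y)$ converges weakly to an operator that is a scalar on each sector.
\end{lem}

\begin{proof}
By \eqref{shift}, $\Sigma^L(\Psi_{\mu,k})=\Psi_\mu[\tau_1^L\xi^k]$. Fix $G\in\cL_{n,\beta}$. For a continuous function $y:\T^m\to(\C^2)^{\ot m}$, put $N=n+m$ and
\[
G_L(y)=\frac{N!}{n!}\,\Pi_N\Big(\prod_{l>n}\tau_1(\xi_l)^{-L}\;y(\xi_{n+1},\dots,\xi_N)\ot G\Big).
\]
We apply to $G_L(y)$ the three parts of $\Psi_\mu[\tau_1^L\xi^k]$ given by \eqref{action}. The part $C$ tends to zero, since $|\tau_1(\pm\xi_*)|<1$. The part $Z^\dagger$ gives exactly $G_L(2g(x\xi)^kv_{-\mu}\ot y)$, since $\tau_1(x\xi)=\tau_1(\xi)^{-1}$.

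For the part $Z$, write $\Pi_N$ as $\Pi_{N-1}$ times an average over $4N$ coset representatives. Each of them puts one of $\pm\xi_N^{\pm1}$ in some place $l$. If $l\le n$, or if $\xi_N$ is inverted, the integrand contains $\tau_1(\xi_N)^L$ or $\tau_1(\xi_N)^{2L}$, and its remaining dependence on $L$ is a phase in the other variables. As $\tau_1$ is nonconstant, analytic and unimodular on $\T$, these terms tend to zero in norm by the Riemann--Lebesgue lemma.

The other $2m$ representatives can be chosen to permute the last $m$ variables and change their signs. They preserve $\prod_{l>n}\tau_1(\xi_l)^{-L}$, as $L$ is even. By \eqref{S}, they contribute $G_L(y')$, where $y'$ depends only on $y,\mu,k$ and the parity of $n+|\beta|$.

By induction, $\Sigma^L(Y)G=\sum_mG_L(y_m)+o(1)$, where $y_m$ is a function of $m$ variables depending only on $Y$ and the sector. The terms with $m>0$ tend weakly to zero, and $G_L(y_0)=y_0G$.
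\end{proof}

For $v\in\cV$, define the trace class operator $\rho_L$ by $\tr(\rho_LY)=\la v,\Sigma^L(Y)v\ra$. Thus $\rho_{L+1}=\sum_\mu\Phi_\mu(1)\rho_L\Phi_\mu(1)^\dagger$. By \eqref{adj}, $x^D\Phi_\mu(1)^\dagger=\Phi_{-\mu}(1)x^D$, so this recursion fixes the trace class operator $x^{2D}$. Hence $0\le\rho_L\le\mathrm{const}\cdot x^{2D}$, and the $\rho_L$ are precompact in trace norm.

Polynomials in the modes are $\sigma$-weakly dense in the bounded operators, by Lemma \ref{bounded}. So Lemma \ref{mixing} shows that $\rho_{2L}$ converges in trace norm, to a limit that depends only on the norms of the two components of $v$.

Let $X$ commute with $\pi(\fA)$. Then $X=\Sigma^L(X_L)$ with $\|X_L\|=\|X\|$, and $\la v,Xv\ra=\tr(\rho_LX_L)$ for all $L$. So $\la v,Xv\ra$ depends only on those two norms. This means that $X$ is a scalar on each sector, and part (1) of Theorem \ref{main} is proved.

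\subsection{Classification of the ground states}
A state $\omega$ on $\fA$ is a ground state if $\omega(A^\dagger[H_{L+1},A])\ge0$ for all $L$ and all $A\in\fA_L$. Ground states are invariant under the time evolution. They form a weak$^*$ compact convex set whose extreme points are pure \cite[Section 5.3.3]{BR}.

\begin{prop}\label{normal}
Every pure ground state $\omega$ is given by a density matrix on $\cH$.
\end{prop}

\begin{proof}
We regard density matrices on $\cH$ as states of $\fA$ through $\pi$, and pass to subsequences freely.

\emph{Step 1: $\omega$ is a limit of density matrices supported in some $\cH_{\le N}$.} Any prescribed state of the first $L$ sites can be prepared by operators $A_m\in\fA_L$ with $\sum A_m^\dagger A_m=1$. Applied to a state $\omega'$, this operation changes the expectation of $H_{L+1}$ by $\sum_m\omega'(A_m^\dagger[H_{L+1},A_m])$. Let $C_0$ be the norm of one bond term.

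First prepare $\omega_\emptyset|_{\fA_L}$ from $\omega$. The ground state condition gives $\omega(H_L)\le\omega_\emptyset(H_L)+2C_0$. Next prepare $\omega|_{\fA_L}$ from $\omega_\emptyset$. By \eqref{comm}, the resulting density matrices $\rho_L$ satisfy $\tr(\rho_LH)\le4C_0$. They converge to $\omega$.

Average $\rho_L$ over a time interval whose length tends to infinity slowly. The limit is still $\omega$, and now $[e^{\mathrm itH},\rho_L]\to0$ in trace norm for each $t$. Take smooth functions with $\phi_1^2+\phi_2^2=1$, such that $\phi_1$ and $1-\phi_2$ have compact support and $\phi_1=1$ on $[0,8C_0]$. Then $\rho_L-\sum_j\phi_j(H)\rho_L\phi_j(H)\to0$ in trace norm. So the limit of $\phi_1(H)\rho_L\phi_1(H)$ is dominated by $\omega$ and has mass at least $1/2$. By purity it is a multiple of $\omega$. Since $H\ge n\varepsilon(1)$ on $\cL_{n,\beta}$, the claim follows.

Take $N$ minimal, and let $\rho_L\to\omega$ be supported in $\cH_{\le N}$. On compact operators, $\rho_L$ converges to some trace class $\rho\ge0$, and $\rho\le\omega$ on $\fA$. If $\rho\ne0$, purity finishes the proof. So assume $\rho=0$. Then $N\ge1$, because $\cH_{\le0}$ is finite-dimensional. We shall remove a distant spinon and contradict the minimality of $N$.

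\emph{Step 2: a distant spinon is present.} Put $\cN_R=\sum_\mu\sum_{k>R}Z_{\mu,k}^\dagger Z_{\mu,k}$. On $\cL_{n,\beta}$ it equals $2gn\,\Pi_nQ_R\Pi_n$, where $Q_R$ projects onto the monomials $\xi_1^{-k_1}\cdots\xi_n^{-k_n}$ with $k_n>R$.

Let $\nu:\mathbb R^n\setminus0\to[0,1]$ be continuous and homogeneous of degree zero. Choose it equal to $1$ where $k_n=\max_l|k_l|$, and to $0$ where $k_n\le\frac12\max_l|k_l|$. We view $\nu$ as a Fourier multiplier and work modulo compact operators. Then $Q_R\ge\nu$, and the $2^nn!$ images of $\nu$ under signed permutations add up to at least $1$. Moreover $\nu$ commutes with multiplication by continuous functions, because $\nu(k+k')-\nu(k)\to0$ as $k\to\infty$. The $U_\gamma$ are continuous, so all these images have the same compression by $\Pi_n$. Hence $\Pi_nQ_R\Pi_n\ge(2^nn!)^{-1}\Pi_n$ modulo compact operators.

Since $\rho=0$, we can let $R=R_L\to\infty$ so slowly that $\tr(\rho_L\cN_R)$ stays bounded away from zero. The operators $\sum_\mu\sum_{k>R}Z_{\mu,k}\rho_LZ_{\mu,k}^\dagger$ are supported in $\cH_{\le N-1}$, and converge to a nonzero positive functional $\omega'$ on $\fA$.

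\emph{Step 3: its removal does not change the state.} Let $A\in\fA_m$. By \eqref{shift}, $\pi(A)$ commutes with $\Psi_\mu[\alpha]$ whenever $(\xi^2-q)^m$ divides $\alpha$. The remainder of $\xi^k$ modulo $(\xi^2-q)^m$ has coefficients $O(k^mx^{k/2})$. So $\|[\pi(A),\Psi_{\mu,k}]\|$ decays exponentially as $k\to+\infty$. By \eqref{action}, so does the norm of $\Psi_{\mu,k}-Z_{\mu,k}$ on $\cH_{\le N+1}$. Therefore
\[
\omega'(A)=\lim_L\tr\big(\rho_L\,\pi(A)\,\cN_R\big),\qquad|\omega'(A)|\le2gN\,\omega(AA^\dagger)^{1/2}.
\]
In the GNS representation of $\omega$, with cyclic vector $\psi$, it follows that $\omega'(A)=\la\psi,A\psi'\ra$ for some vector $\psi'$. This representation is irreducible and $\omega'$ is Hermitian, so $\psi'$ is a multiple of $\psi$. Thus $\omega'$ is a positive multiple of $\omega$, which contradicts the minimality of $N$.
\end{proof}

By part (1) of Theorem \ref{main}, a pure ground state is therefore a vector state in one sector. By irreducibility, a vector in $\cH^{(i)}$ defines a ground state exactly when it is an eigenvector for the bottom of the spectrum of $H$ on $\cH^{(i)}$. Now use \eqref{Ej}. On $\cH^{(0)}$ the bottom is the simple eigenvalue $0$. On $\cH^{(1)}$ it is the simple eigenvalue $E_1$ if $1\in J$. If $1\notin J$ it is $\varepsilon(1)$, which is not an eigenvalue. The Krein--Milman theorem gives part (3), and Theorem \ref{main} is proved.

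\section{Concluding remarks}

The Hamiltonian has exactly $2^{|J|}$ independent eigenvectors, and the rest of its spectrum is absolutely continuous. The gap above $B_\emptyset$ in its sector is $\varepsilon(1)+E_1$ if $1\in J$, and $2\varepsilon(1)$ otherwise. The middle matrix in \eqref{S} is the boundary $S$-matrix of a spinon, including its scalar factor. As $h_\perp\to0$, the hyperbola and the ellipse in \eqref{J} end at the two critical fields $h_\pm$ of \cite{JKKKM}. The hyperbola $|r_1|=x$ is also the threshold at which the surface energy of \cite{QCYSW} changes form.

Any limit of ground states of finite open chains, with arbitrary fields at the far end, is a ground state of \eqref{Ham}. So for $h_\parallel^2\ge h_-(h_-+h_\perp^2)$ these states converge to $\omega_\emptyset$, whatever the far field and the parity of the length. On the other side of the hyperbola, the far end can only change the weights of $\omega_\emptyset$ and $\omega_{\{1\}}$.

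The problem posed in \cite{BB17} also asks for integral formulas for correlation functions and form factors, which are not derived here. Complex boundary parameters, and in particular triangular boundaries, lie outside our Hilbert space framework. For $h_\perp=0$ the spectrum in each sector follows by norm continuity in the field, but the analogue of part (2) for the augmented $q$-Onsager algebra is not addressed. Finally, Theorem \ref{plancherel} is a branching law for the simplest quantum affine symmetric pair, and it is natural to ask for its extension to higher level and rank.

\appendix
\section{The norm of the boundary states}

We prove Proposition \ref{norm} for $\beta$ in the sector $0$. The eigenspace of $\W_0$ that contains $B_\beta$ is identified with the ring of symmetric functions, and $B_\beta$ then becomes Gaussian. This is suggested by the Gaussian boundary states of \cite{JKKKM,MW}. For the link between vertex operators and symmetric functions, see \cite{BV}.

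Let $d$ be the homogeneous degree, which counts the $f_0$. On $V(\Lambda_i)$, the part of $\Psi_-(\xi)$ that raises $d$ by $l$ is proportional to $\xi^{2l-i}$. We use two consequences of the bosonization \cite[Chapters 5 and 6]{JM}:
\begin{itemize}
\item the space of $h_1$-weight $m$ has graded dimension $t^{\lfloor m^2/4\rfloor}/(t;t)_\infty$;
\item $\Psi_\pm$ has a nonzero matrix element from the lowest vector of weight $\pm m$ to that of weight $\pm(m-1)$.
\end{itemize}
Let $\cV[m]$ be the eigenspace of $\W_0$ for $\theta(q^ma)$ in the sector $m$ mod $2$. It has the same graded dimension as the weight space. Let $w_m$ be its lowest vector. By \eqref{eig}, $\Psi_\mu(\xi)$ maps $\cV[m]$ into $\cV[m-1]\oplus\cV[m+1]$, and on each of these two blocks $\Psi_+(\xi)$ is a nonzero constant times $\xi\Psi_-(\xi)$. The functional $\la B_\beta,\cdot\,\ra$ vanishes on $\cV[m]$ for $m\ne0$.

Let $m\ge1$. The vectors $w_{\pm m}$ lie in the irreducible $U_1$-module generated by the lowest vector of weight $m$. The block of $\Psi(\xi)$ from this module to degree $\lfloor(m-1)^2/4\rfloor$ is nonzero, hence injective. The spaces $\cV[\pm(m+1)]$ vanish in that degree. So $\Psi_-(\xi)w_{\pm m}$ contains $w_{\pm(m-1)}$ with a nonzero coefficient, proportional to $\xi^{-m}$.

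\smallskip
\emph{Step 1: two generating functions.} Put
\[
\tilde c(z)=(1-z/q^2)c(z)=\exp\Big(-\sum_{k\ge1}\frac{z^k}{k(1+q^{2k})}\Big),
\]
and define $O_n$ by
\[
\Psi_-(\xi_1)\cdots\Psi_-(\xi_n)=\prod_{l<m}\xi_l\,\tilde c(z_m/z_l)\;O_n(\xi).
\]
By Step 2 of Proposition \ref{wave}, the matrix elements of $O_n$ are rational, with possible poles at $z_m=q^2z_l$ for $l<m$ only. By \eqref{exch} they are symmetric. So they are Laurent polynomials.

Let $X^\pm(z)$ be the component in $\cV[0]$ of $(\xi_1\cdots\xi_n)^nO_n(\xi)w_{\pm n}$. Each factor $\Psi_-$ must move one step towards $\cV[0]$. So the exponents of $\xi_n$ in $X^\pm$ are even and nonnegative. By symmetry, $X^\pm$ is a power series in $z_1,\dots,z_n$. Counting exponents, its part of degree $k$ lies in the part $\cV[0]_k$ of degree $d=k$. Its constant term is a product of the nonzero coefficients found above. We normalize $w_{\pm n}$ so that $X^\pm(0)=|0\ra$.

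\smallskip
\emph{Step 2: their inner product.} The function $\la w_{-n},O_{2n}w_n\ra$ is a symmetric Laurent polynomial in $2n$ variables. It is homogeneous of degree $-2n^2$, and all its exponents are at least $-n$. So it is a monomial.

By \eqref{adj}, $\Psi_-(\bar\xi)^\dagger=\Psi_+(x/\xi)$, and on each block $\Psi_+$ can be traded for $\Psi_-$. Hence the inner product of $X^-$ and $X^+$ is this monomial, times another monomial, times the factors $\tilde c$ that link the two groups of variables. Its constant term is $1$. Therefore, with $p_k$ the power sums,
\begin{equation}\label{XX}
\la X^-(\bar y),X^+(z)\ra=\prod_{l,m}\tilde c(y_lz_m/q^2)=\exp\sum_{k\ge1}\frac{p_k(y)p_k(z)}{\varsigma_k},
\end{equation}
where $\varsigma_k=-kq^{2k}(1+q^{2k})$.

In degrees up to $n$, expand $X^\pm=\sum_\lambda X_\lambda^\pm p_\lambda$ over partitions. If $\lambda$ has $m_k$ parts equal to $k$, put $\varsigma_\lambda=\prod_km_k!\,\varsigma_k^{m_k}$. Then \eqref{XX} says that $\la X_\lambda^-,X_{\lambda'}^+\ra=\delta_{\lambda\lambda'}/\varsigma_\lambda$. The dimension of $\cV[0]_k$ is the number of partitions of $k$. So these two families are biorthogonal bases. The component $B_{\beta,k}$ of $B_\beta$ of degree $k\le n$ thus satisfies
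\begin{equation}\label{Bk}
\|B_{\beta,k}\|^2=\sum_{|\lambda|=k}\varsigma_\lambda\,\la B_\beta,X_\lambda^+\ra\la X_\lambda^-,B_\beta\ra .
\end{equation}

\smallskip
\emph{Step 3: the boundary state is Gaussian.} Take $a'=a$ for the sign $+$ and $a'=-1/a$ for the sign $-$. Put $s^\pm=1/(a'b')$, so that $\{s^+,s^-\}=\{s_1,s_2\}$. The vector $F_n^\beta(w_{\pm n};\xi)$ is an extreme eigenvector of $\W_0$. By \eqref{eig} it is a product vector whose rightmost factor is $a'\xi_1v_++v_-$. From \eqref{K},
\[
\frac{K_\beta(\xi)}{\ell(\xi)}\,(a'\xi v_++v_-)=\frac{z-s^\pm/q}{1-s^\pm z/q}\,(a'\xi^{-1}v_++v_-).
\]
Let $G=\la B_\beta,X^\pm\ra/\big(\prod_l\varphi(z_l)\prod_{l<m}c(z_lz_m)\big)$, a symmetric power series. The component of $P$ in \eqref{FP} along $v_-^{\ot n}$ is
\[
(\xi_1\cdots\xi_n)^{-n}\prod_{l<m}\xi_l\Big(1-\frac{z_m}{q^2z_l}\Big)\;G .
\]
The prefactor is homogeneous, so $G$ is a polynomial. Relation \eqref{refl} says that $G/Q$ is invariant under $z_1\to1/z_1$, where
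\[
Q(z_1)=(1-s^\pm z_1/q)\prod_{m>1}(1-z_1z_m/q^2).
\]
For generic $s^\pm,z_2,\dots,z_n$, the functions $Q(z_1)$ and $Q(1/z_1)$ have no common zero. Then $G/Q$ has no pole on the Riemann sphere, and is independent of $z_1$. By symmetry, and by continuity in $a,b$,
\begin{equation}\label{BX}
\begin{aligned}
\la B_\beta,X^\pm(z)\ra&=\prod_l\varphi(z_l)(1-s^\pm z_l/q)\prod_{l<m}\tilde c(z_lz_m)\\
&=\exp\sum_{k\ge1}\frac{l_k^\pm p_k-\frac12p_k^2}{k(1+q^{2k})},
\end{aligned}
\end{equation}
where
\[
l_k^\pm=(s^\mp/q)^k-(qs^\pm)^k+\tfrac12\big(1+(-1)^k\big)(q^k-1).
\]

\smallskip
\emph{Step 4: summation.} For the bilinear form $(p^m,p^{m'})=\delta_{mm'}m!\,\varsigma^m$, Mehler's formula reads
\[
\big(e^{\alpha p^2/2+\alpha_+p},e^{\alpha p^2/2+\alpha_-p}\big)=\frac1{\sqrt{1-\alpha^2\varsigma^2}}\exp\frac{\varsigma\alpha_+\alpha_-+\frac12\alpha\varsigma^2(\alpha_+^2+\alpha_-^2)}{1-\alpha^2\varsigma^2}.
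\]
Apply it to each $p_k$ in \eqref{Bk} and \eqref{BX}, and put $u_k=(q^2t)^k$. Since $n$ is arbitrary, we obtain the identity of formal series
\[
\log\sum_{k\ge0}t^k\|B_{\beta,k}\|^2=-\sum_{k\ge1}\bigg[\frac{\log(1-u_k^2)}2+\frac{2u_kl_k^+l_k^-+u_k^2\big((l_k^+)^2+(l_k^-)^2\big)}{2k(1+q^{2k})(1-u_k^2)}\bigg].
\]
By hypothesis, $\varrho=x\max(1,|s_1|,|s_2|)<1$. Fix $t_0>1$ with $\varrho t_0^3<1$. Uniformly for $|t|\le t_0$, the $k$th bracket equals $(s_1s_2t)^k/k+O(\varrho^kt_0^{3k})$. So $\sum_kt^k\|B_{\beta,k}\|^2$ is the Taylor series of $1-s_1s_2t$ times a function holomorphic in $|t|<t_0$. It converges at $t=1$, and hence $B_\beta\in\cH$. Setting $t=1$ and collecting the terms in $s_1s_2$, in each $s_j$ alone, and in neither, gives the product in Proposition \ref{norm}. \qed

\end{document}
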